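\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{setup}[thm]{Geometric Setup}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Cs}{\mathrm{C}^*}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Ric}{Ric}
\title{Positive scalar curvature on fiber bundles over aspherical manifolds: reduction to the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

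\begin{document}
\maketitle

\begin{abstract}
Let $N\hookrightarrow M\twoheadrightarrow B$ be a fiber bundle of closed manifolds, where $B$ is aspherical of dimension $q$ and $\dim M\geq5$. We prove that if $M$ admits positive scalar curvature, then so does $N\times T^q$. There is no hypothesis on $\pi_1(B)$, no spin condition and no upper bound on the dimension. In particular, the Rosenberg index of a spin fiber is an obstruction on $M$, as Zeidler showed for spin bundles with $\pi_1(B)$ of finite asymptotic dimension. If $\dim M\leq11$, an orientable fiber of dimension at least five inherits positive scalar curvature itself. The proof combines a recent metric deformation due to OpenAI with a new doubling theorem, which takes the place of smooth $\mu$-bubbles in high dimensions. We also treat submanifolds of codimension one and two.
\end{abstract}

\section{Introduction}

This note is concerned with the following situation.

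\begin{setup}\label{setup}
The manifold $M$ is smooth, closed, connected and $m$-dimensional. It contains a closed connected submanifold $N$ whose normal bundle is trivial of rank $q\geq1$. We write $\Gamma=\pi_1(M)$ and $\Lambda=\pi_1(N)$. Neither manifold is assumed to be spin or orientable.
\end{setup}

We ask which properties of $N$ prevent $M$ from carrying a metric of positive scalar curvature (psc). For spin manifolds, the natural candidate is the Rosenberg index $\alpha^\Lambda(N)$. It lies in the K-theory of the group $\Cs$-algebra $\Cs_\epsilon\Lambda$, where $\epsilon\in\{\mathrm{red},\max\}$. Hanke, Pape and Schick \cite{HPS15} showed that it is an obstruction on $M$ if $q=2$, under assumptions on $\pi_1$ and $\pi_2$. In arbitrary codimension, Zeidler proved the following.

\begin{thm}[{\cite[Theorem 1.5]{Zei17}}]\label{thm:zeidler}
Let $M$ be spin and let $N$ be the fiber of a bundle $M\twoheadrightarrow B$ over an aspherical manifold whose fundamental group has finite asymptotic dimension. Then $\alpha^\Lambda(N)\neq0$ implies $\alpha^\Gamma(M)\neq0$, and hence that $M$ has no psc metric.
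\end{thm}

\begin{rem}\label{rem:history}
Transfer maps for more general submanifolds were later constructed in \cite{Eng18,KS21,NSZ21}. Beyond codimension two, their application to scalar curvature depends on a form of the strong Novikov conjecture. Minimal hypersurfaces give non-spin results in low dimensions; see \cite{CRZ23} and the work of He \cite{He24} on a relative aspherical conjecture.

In 2026, a preprint of OpenAI \cite{OAI26a} showed that no closed aspherical manifold admits psc. This is the case where $N$ is a point. Building on it, Ma, Wang, Xie, Yu and Zhu \cite[Theorem 1.3]{MWXYZ26} proved that the Dirac class of a closed spin manifold vanishes in $\mathrm{KO}^\Gamma_m(\underline{\mathrm E}\Gamma)$ if and only if its product with some power of the Bott manifold admits psc. Together with a transfer in equivariant KO-homology, this removes the asymptotic dimension from the last assertion of Theorem~\ref{thm:zeidler}. It is the strongest earlier result on this problem that we know. It requires a spin structure, and it detects only obstructions that survive products with the Bott manifold.
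\end{rem}

\subsection{Obstructions on fiber bundles and in low codimension}

Our main result reduces the problem to the trivial bundle over the torus.

\begin{thm}\label{thm:main}
Let $N\hookrightarrow M\twoheadrightarrow B$ be a smooth fiber bundle over a closed aspherical $q$-manifold, and let $m\geq5$. If $M$ admits psc, then $N\times T^q$ admits psc.
\end{thm}

Since $N\times T^q$ is itself such a bundle, no stronger conclusion about the pair $(N,q)$ is possible. For $m\geq5$, some $N$-bundle over some closed aspherical $q$-manifold admits psc if and only if $N\times T^q$ does. We record two consequences.

\begin{cor}\label{cor:index}
Let $N$ be spin with non-zero Rosenberg index, in real or complex K-theory and for either completion. Then no $N$-bundle over a closed aspherical manifold admits psc.
\end{cor}

\begin{cor}\label{cor:eleven}
In Theorem~\ref{thm:main}, suppose that $N$ is orientable, $\dim N\geq5$ and $m\leq11$. If $M$ admits psc, then so does $N$.
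\end{cor}

\begin{rem}
These results go beyond index theory even for products of spin manifolds. Let $N$ be Schick's spin $5$-manifold \cite{Sch98}. It has no psc metric, but its product with a power of the Bott manifold has one (see \cite{Ros07}). The latter property passes to $N\times B$, so the criterion of \cite{MWXYZ26} gives no obstruction there. By Corollary~\ref{cor:eleven}, $N\times B$ has no psc metric for any closed aspherical $B$ of dimension at most six.

The bound $m\leq11$ enters only through Rosenberg's $S^1$-stability conjecture \cite{Ros07}, which predicts that circle factors can be cancelled. For $\dim N=4$ they cannot always be cancelled, as is explained there.
\end{rem}

In codimension one and two, the bundle structure is not needed. The next theorem is a counterpart, without spin or upper dimension bound, of results in \cite{HPS15,Zei17,CRZ23}.

\begin{thm}\label{thm:lowcodim}
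Let $q\in\{1,2\}$ and $m\geq5$. Suppose that $\Lambda\to\Gamma$ is injective and $\pi_2(N)\to\pi_2(M)$ is surjective. If $M$ admits psc, then $N\times T^q$ admits psc.
\end{thm}

\begin{rem}
We do not prove $\alpha^\Gamma(M)\neq0$ for arbitrary $B$. Already for $N$ a point, this is an instance of the strong Novikov conjecture. Proposition~\ref{prop:BC} shows by standard methods that this part of Theorem~\ref{thm:zeidler} extends to bases whose fundamental group embeds coarsely into Hilbert space.
\end{rem}

\subsection{Doubling in place of smooth bubbles}

For a metric $g$ and a smooth function $t$, consider the weighted scalar curvature
\[
S(g,t)=\scal_g+2\Delta t-|dt|^2,\qquad \Delta=\dv\nabla .
\]
A \emph{domain} is a compact smooth submanifold of codimension zero, possibly disconnected. Its mean curvature is the trace of the second fundamental form $\II$ of its boundary, with the sign that is positive for Euclidean balls. The main new ingredient of the proof is the following.

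\begin{thm}[Doubling theorem]\label{thm:doubling}
Let $(V,g)$ be a Riemannian manifold without boundary of dimension $m\geq3$, and let $A\subseteq V$ be compact. Let $\sigma>0$ and $\ell>\pi/\sqrt\sigma$. Suppose that the open $\ell$-neighborhood $U$ of $A$ is relatively compact, and that $S(g,t)\geq\sigma$ on $U$ for some $t\in C^\infty(V)$. Then $A$ lies in the interior of a domain $\Omega\subseteq U$ which carries a psc metric with strictly mean convex boundary. In particular, the double of $\Omega$ admits psc.
\end{thm}

In low dimensions, Gromov's $\mu$-bubbles produce a psc hypersurface in every sufficiently wide band \cite{Gro23,Rad23}. In high dimensions they may be singular. Non-existence theorems can still be proved then, for instance for enlargeable manifolds \cite{BZ26}. A surgery argument, however, needs a closed smooth psc manifold as its input, and Theorem~\ref{thm:doubling} supplies one.

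To create a wide band we use the deformation of \cite{OAI26a}, which is the subject of Section~\ref{sec:short}. It plays the role that Dranishnikov's hypereuclidean theorem has in \cite{Zei17}. Section~\ref{sec:doubling} proves the doubling theorem, and Section~\ref{sec:bundles} contains the topological arguments.

\section{Shortening Lipschitz functions}\label{sec:short}

The result of this section, Proposition~\ref{prop:short}, is not new. It is a version of the deformation in \cite{OAI26a}; see also \cite[Section 3]{OAI26b} and \cite[Section 4]{MWXYZ26}. From the OpenAI preprints we take the rank-one change of metric with its compensating weight, the suppression of small slopes, the telescoping trace and the logarithmic loss. We give a full proof of the form we need, so that our theorems do not depend on these preprints.

In this section $(V,g)$ is a closed Riemannian $m$-manifold and $t\in C^\infty(V)$. We write $\dv_tX=\dv X-X(t)$ for the divergence with respect to $e^{-t}\vol_g$.

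\subsection{A quasilinear equation}

A \emph{profile} is a smooth function $a\colon[0,\infty)\to[0,1)$ with $a'>0$ such that $a(s)/s$ is a smooth function of $s^2$. For $u\in C^\infty(V)$ we put
\[
s=|du|,\qquad X_u=\frac{a(s)}s\,\nabla u .
\]

\begin{lem}\label{lem:pde}
Let $a$ be a profile and $J$ a smooth function of $s^2$ with $\inf J>0$. Let $\beta\colon I\to\R$ be an odd diffeomorphism from an open interval with $\inf\beta'>0$. For every $F\in C^\infty(V)$ there is $u\in C^\infty(V)$ such that $u-F$ takes values in $I$ and
\[
\dv_tX_u=J\cdot\beta(u-F).
\]
\end{lem}

\begin{proof}
We use the continuity method for the data $\lambda F$, $0\leq\lambda\leq1$, starting from $u=0$. Write $X=X_u$. Then $\nabla X=\mathcal A\circ\nabla^2u$, where $\mathcal A$ is symmetric with the positive eigenvalues $a'(s)$ and $a(s)/s$. The linearized equation is elliptic with zeroth order coefficient $-J\beta'<0$, and hence invertible. It remains to give a priori estimates.

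At a maximum of $u-\lambda F$ we have $J\beta(u-\lambda F)\leq\dv_tX_{\lambda F}$, and at a minimum the reverse inequality holds. So $u-\lambda F$ stays in a fixed compact subset of $I$. Next, evaluate the Bochner identity
\[
\dv_t(\nabla_XX)=X(\dv_tX)+\tr\bigl((\nabla X)^2\bigr)+(\Ric+\nabla^2t)(X,X)
\]
at a positive maximum of $s$. Since $\nabla_XX=a\mathcal A\nabla s$, the left side is non-positive there. The trace term is non-negative because $\mathcal A$ is positive definite. As $ds=0$, we obtain
\[
aJ\beta'\cdot(s-|dF|)\leq X(\dv_tX)\leq Ca^2,
\]
which bounds $s$. The equation is therefore uniformly elliptic. The H\"older estimate for the gradient \cite[Chapter 13]{GT01} and the Schauder estimates bound all derivatives.
\end{proof}

\subsection{The deformation}

\begin{lem}\label{lem:identity}
Let $a$ be a profile such that $l=\sqrt{1-a^2}$ satisfies $-1\leq sl'/l\leq0$. Given $u\in C^\infty(V)$, put $X=X_u$, $H=\dv_tX$ and
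\[
\hat g^{-1}=g^{-1}-X\otimes X,\qquad \hat t=t-\log l(s).
\]
Then $\hat g\geq g$ and $|du|_{\hat g}=sl(s)$. Where $du\neq0$, we have with $\nu=\nabla u/s$
\[
S(\hat g,\hat t)\geq S(g,t)+2X(H)+H^2+\nu(a)^2 .
\]
\end{lem}

\begin{proof}
Near a point with $du\neq0$, write $g=s^{-2}du^2+\gamma$, where $\gamma$ is the family of metrics on the level sets. Then $\hat g=(sl)^{-2}du^2+\gamma$, which gives the first two claims. Let $\II$ be the second fundamental form of the level sets. We have
\begin{align*}
\scal_g&=\scal_\gamma-2\nu(\tr\II)-(\tr\II)^2-|\II|^2-2s\Delta_\gamma s^{-1},\\
\Delta t&=\Delta_\gamma t-\langle d\log s,dt\rangle_\gamma+\nu\nu(t)+(\tr\II)\,\nu(t).
\end{align*}
With $Q(Y)=2Y(\dv_tY)+(\dv_tY)^2$, these formulas combine to
\[
S(g,t)=S(\gamma,t+\log s)-|d\log s|_\gamma^2-|\II|^2-Q(\nu).
\]
Passing to $(\hat g,\hat t)$ multiplies each of $s$, $\II$ and $\nu$ by $l$. It changes neither $t+\log s$ nor the weighted measure, so $Q$ remains the same operator. The assumption on $l$ gives $|d\log(sl)|_\gamma\leq|d\log s|_\gamma$. Hence
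\[
S(\hat g,\hat t)-S(g,t)\geq Q(\nu)-Q(l\nu).
\]
For any function $f$, expansion yields
\[
Q(f\nu)=f^2Q(\nu)+2(\dv_t\nu)\,\nu(f^2)+\nu\nu(f^2)-\nu(f)^2 .
\]
Add the cases $f=l$ and $f=a$, and use $l^2+a^2=1$. This shows that $Q(\nu)-Q(l\nu)=Q(X)+\nu(a)^2+\nu(l)^2$.
\end{proof}

\begin{prop}\label{prop:short}
Let $F_1,\dots,F_K\in C^\infty(V)$ satisfy $|dF_i|_g\leq1$, and let $R,\varepsilon>0$. There are a metric $g'\geq g$ and smooth functions $t',F'_1,\dots,F'_K$ such that
\[
|F_i'-F_i|\leq R,\qquad |dF'_i|_{g'}\leq\varepsilon,\qquad S(g',t')\geq S(g,t)-C_m\frac{1+\log K}{R^2}
\]
at every point. The constant $C_m$ depends only on $m$.
\end{prop}

\begin{proof}
First let $\varepsilon=1/4$. Put $p=1+\log K$ and $\tau=e^{-p}$. Choose a smooth function $\omega\colon(0,\infty)\to(0,1]$ which is a multiple of $r^2$ near $0$, equals $1$ on $[1/4,\infty)$, and satisfies $\int_0^{1/8}\omega(r)\,dr/r\leq\tau^2/2$. Set
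\[
l(s)=\exp\Bigl(-\int_0^s\omega(r)\frac{dr}r\Bigr),\qquad a=\sqrt{1-l^2}.
\]
Then $a$ is a profile as in Lemma~\ref{lem:identity}. Moreover, $sl(s)\leq1/4$ for all $s$, and $a(s)\leq\tau$ for $s\leq1/8$. Define
\[
J=(a^2+\tau^2)^{\frac12(1-\frac1p)},\qquad \beta(x)=\frac{\pi p}R\tan\frac{\pi x}{2R}\quad(|x|<R).
\]
These functions satisfy
\begin{equation}\label{eq:J}
a^2\leq J^2\leq e^2(a^2+\tau^2),\quad 0\leq a\,\partial_aJ\leq\Bigl(1-\frac1p\Bigr)J,\quad \frac{\beta^2}p-2\beta'=-\frac{\pi^2p}{R^2}.
\end{equation}

Start with $(g_0,t_0)=(g,t)$. For $i=1,\dots,K$, let $F_i'=u$ be the solution from Lemma~\ref{lem:pde} for $(g_{i-1},t_{i-1})$ and $F_i$. Put $X_i=X_u$, and let $(g_i,t_i)$ be the pair from Lemma~\ref{lem:identity}. Then $|F'_i-F_i|<R$ and $|dF_i'|_{g_K}\leq|dF_i'|_{g_i}\leq1/4$.

To estimate the curvature in step $i$, work where $du\neq0$. Let $b=|\nu|_g\leq1$ be the length of $\nu$ in the \emph{initial} metric, so that $|\nu(F_i)|\leq b$. Since $H=J\beta$,
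\[
X_i(H)\geq(a\,\partial_aJ)\beta\,\nu(a)+aJ\beta'\cdot(s-b).
\]
Completing the square in $\nu(a)$ and using \eqref{eq:J}, we get
\[
S(g_i,t_i)-S(g_{i-1},t_{i-1})\geq J^2\beta^2/p+2aJ\beta'\cdot(s-b).
\]
If $s\geq b$, this is non-negative. If $s<b$, it is at least $-\pi^2pR^{-2}J^2$. In the latter case either $s\leq1/8$ and $a\leq\tau$, or $b>1/8$ and $a\leq8ab=8|X_i|_g$. Thus
\[
S(g_i,t_i)-S(g_{i-1},t_{i-1})\geq-\pi^2e^2pR^{-2}\bigl(64|X_i|_g^2+2\tau^2\bigr).
\]
This inequality extends to the closure of $\{du\neq0\}$ by continuity, and outside that closure nothing has changed. Now $\sum_iX_i\otimes X_i=g^{-1}-g_K^{-1}\leq g^{-1}$, so $\sum_i|X_i|_g^2\leq m$. Also $K\tau^2\leq1$. Summing over $i$ proves the case $\varepsilon=1/4$.

For general $\varepsilon$, repeat this finitely many times. In round $j=0,1,\dots$, apply the first case to $4^j$ times the current functions, with $2^{j-1}R$ in place of $R$. The functions move by at most $2^{-j-1}R$, and the losses of curvature form a geometric series with ratio $1/4$.
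\end{proof}

\section{The doubling theorem}\label{sec:doubling}

We will find a domain $\Omega$, with outer normal $\nu$ and mean curvature $H$, and a smooth vector field $Z$ such that
\begin{equation}\label{eq:goal}
\scal_g+2\dv Z-|Z|^2>0\ \text{ on }\Omega,\qquad H>\langle Z,\nu\rangle\ \text{ on }\partial\Omega .
\end{equation}
The domain is obtained by shrinking a possibly singular $\mu$-bubble. Where the bubble is nearly flat, $Z$ compensates for its negative mean curvature. Everywhere else, the shrinking is arranged to make the mean curvature large.

\subsection{Smoothing from barriers}

The idea of smoothing a bubble by moving it inward and rounding the corners is due to Gromov \cite{Gro14}. We need a version with a vector field, which we obtain from partially convex functions in the spirit of \cite{Wu87}.

\begin{defi}
Let $C\subseteq V$ be compact and $Z$ a smooth vector field on $V$. A \emph{$Z$-barrier} at $x\in\partial C$ is a smooth function $\phi$ near $x$ such that $\phi\leq0$ on $C$ and, at the point $x$,
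\[
\phi=0,\qquad d\phi\neq0,\qquad \tr_{\ker d\phi}\nabla^2\phi>Z(\phi).
\]
\end{defi}

The last condition says that $\{\phi\leq0\}$ satisfies $H>\langle Z,\nu\rangle$ at $x$.

\begin{lem}\label{lem:smoothing}
Suppose that $C$ has a $Z$-barrier at every boundary point. Then every compact $A\subseteq\operatorname{int}C$ lies in the interior of a domain $\Omega\subseteq C$ with $H>\langle Z,\nu\rangle$ on $\partial\Omega$.
\end{lem}

\begin{proof}
Given a barrier $\phi$ at $x$, replace it by $e^{\mu\phi}-1-d(x,\cdot)^4$. The Hessian of this function at $x$ is $\mu\nabla^2\phi+\mu^2d\phi\otimes d\phi$. So for large $\mu$ the new function satisfies
\begin{equation}\label{eq:convex}
\tr_P\nabla^2\phi>Z(\phi)\quad\text{for \emph{every} tangent hyperplane }P
\end{equation}
at $x$, and hence on a small closed ball $B_x$ disjoint from $A$. It is negative on $C\cap\partial B_x$. After adding a small constant, it is still negative there and is positive at $x$.

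Choose finitely many of these functions $\phi_j$ such that the sets $\{\phi_j>0\}$ cover $\partial C$. Let $\chi$ be smooth and convex, with $\chi=0$ on $(-\infty,0]$ and $\chi'>0$ on $(0,\infty)$. Extend each $\chi(\phi_j)$ by zero outside its ball, and put $\Phi=\sum_j\chi(\phi_j)$. Then $\Phi$ is continuous on $C$, smooth in the interior, zero near $A$ and positive on $\partial C$. It satisfies \eqref{eq:convex} wherever it is positive. Take $\Omega=\{x\in C:\Phi(x)\leq\eta\}$ for a regular value $0<\eta<\min_{\partial C}\Phi$.
\end{proof}

\subsection{The bubble and the vector field}

A set of locally finite perimeter in an $n$-manifold is \emph{almost minimal} if no modification inside a ball of small radius $\rho$ lowers its perimeter by more than $C\rho^n$. We always use the open representative whose boundary is the support of the perimeter measure. We need the following standard facts; see \cite{Tam84,Giu84,Mag12}.
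\begin{enumerate}
\item[(A)] An almost minimal set and its complement each fill a definite fraction of every small ball centered on the boundary. The boundary is a $C^1$ hypersurface outside a closed singular set.
\item[(B)] Blow-ups of uniformly almost minimal sets at boundary points subconverge to a perimeter minimizer in $\R^n$. The sets converge in $L^1_{\mathrm{loc}}$, and their boundaries converge locally in the Hausdorff sense. Near a regular point of the limit, the boundaries are regular and converge in $C^1$.
\item[(C)] A perimeter minimizer in $\R^n$ with non-empty boundary that contains a half-space, or is contained in one, is a half-space. Hence a boundary point touched by a ball from one side is regular. The regular part of the boundary is dense, real analytic and connected; for the last property see \cite{BG72}.
\end{enumerate}

We now start the proof of Theorem~\ref{thm:doubling}. Choose a domain containing $\overline U$ in its interior, and extend $g$ and $t$ to its double. Treating components separately, we may thus assume that $V$ is closed and connected and that $A\neq\emptyset$. In this subsection, integrals and the perimeter $\Per$ carry the weight $e^{-t}$.

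Choose $0<\sigma'<\sigma$ and $\delta>0$ with $4\delta+\pi/\sqrt{\sigma'}<\ell$, and write $d_A=\dist(\cdot,A)$. Choose domains $D_0\subseteq\{d_A<\delta\}$ and $D_1\subseteq\{d_A>\ell-\delta\}$ whose interiors contain $A$ and $V\setminus U$, respectively. Extend their outer normals to vector fields $\xi_0,\xi_1$ of length at most one, and fix $\kappa>1+\max|\dv_t\xi_j|$. Take the function
\[
\sqrt{\sigma'}\tan\Bigl(\tfrac12\sqrt{\sigma'}\,(d_A-2\delta)_+\Bigr),
\]
keep it constant once it reaches $\kappa$, and mollify. This gives a smooth $k\geq0$ with $k=0$ near $D_0$, $k=\kappa$ on $D_1$, and $\sigma+k^2-2|dk|>0$ on $V$. Finally, choose a smooth $h\geq-k$ with $h=\kappa$ on $D_0$ and $h=-k$ wherever $k>0$.

We construct the bubble from a regularized Jang equation, as in \cite{SY81,Eic09}, because this also provides the vector field. By Lemma~\ref{lem:pde}, for each $L\geq1$ there is a smooth solution of
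\[
\dv_tX_L=v_L+h,\qquad X_L=\frac{L\nabla v_L}{\sqrt{1+L^2|dv_L|^2}} .
\]
The maximum principle gives $|v_L|\leq\max|h|$. We have $X_L(v_L)\geq|dv_L|-1/L$, so testing the equation with $v_L$ bounds $\int|dv_L|$ independently of $L$. Along a sequence $L\to\infty$, therefore, $v_L\to v$ almost everywhere. Fix $c\in(0,1)$ such that $\{v=c\}$ is a null set and
\begin{equation}\label{eq:k}
\sigma+k^2-2|dk|-2ck>0 .
\end{equation}
Put $E=\{v<c\}$.

\begin{lem}\label{lem:bubble}
The set $E$ is almost minimal, and $A\subseteq E\subseteq\overline E\subseteq U$. The regular part $\Sigma$ of $\partial E$ is smooth, with mean curvature $h+c+\nu(t)$.
\end{lem}

\begin{proof}
For a smooth non-increasing function $\eta$ with bounded derivative, integration by parts gives
\[
\int\eta(v_L)(v_L+h)\geq\int|d(\eta\circ v_L)|-O(1/L).
\]
Let $L\to\infty$, and then let $\eta$ tend to the indicator function of $(-\infty,c)$. This yields $\Per(E)\leq\int_E(v+h)$. For every set $E'$ of finite perimeter, $|X_L|\leq1$ gives $\int_{E'}(v+h)\leq\Per(E')$. Moreover $\int_E(v-c)\leq\int_{E'}(v-c)$. Together, these inequalities show that $E$ minimizes
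\[
E'\longmapsto\Per(E')-\int_{E'}(h+c).
\]
This implies almost minimality and the claims about $\Sigma$.

By submodularity of the perimeter and the divergence theorem,
\[
\Per(E\cup D_0)-\Per(E)\leq\Per(D_0)-\Per(E\cap D_0)\leq\int_{D_0\setminus E}\dv_t\xi_0 .
\]
Since $\dv_t\xi_0<h+c$ on $D_0$, minimality forces $D_0\setminus E$ to be null. The same argument for the complement of $E$ shows that $D_1\cap E$ is null.
\end{proof}

If $\partial E=\emptyset$, then \eqref{eq:goal} holds with $\Omega=V$ and $Z=\nabla t$. So assume $\partial E\neq\emptyset$. For each small $r>0$, choose $L=L(r)$ in our sequence so large that
\begin{equation}\label{eq:L}
\vol\bigl(E\cap\{v_L\geq c-1/L\}\bigr)+\vol\bigl(\{v_L\leq c+1/L\}\setminus E\bigr)\leq r^{m+1}.
\end{equation}
Define
\[
Z_r=\nabla t-kX_L,\qquad E_r=\{x\in E:\dist(x,\partial E)\geq r\}.
\]
For $x\in V$, consider also the epigraph
\[
\mathcal E_x=\{(y,z)\in V\times\R: z>L(v_L(y)-v_L(x))\},
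\]
whose boundary passes through $(x,0)$. Its outer normal is the restriction of the unit vector field $(X_L,-\sqrt{1-|X_L|^2})$. The divergence of this field is bounded independently of $L$. By the divergence theorem, the sets $\mathcal E_x$ are almost minimal, uniformly in $x$ and $L$.

\begin{lem}\label{lem:drift}
For small $r$, we have $v_L\leq c$ and $\scal_g+2\dv Z_r-|Z_r|^2>0$ on $E_r$.
\end{lem}

\begin{proof}
Suppose that $x\in E_r$ and $v_L(x)>c$. If $(y,z)\notin\mathcal E_x$ lies in the open $r$-ball about $(x,0)$, then $y\in E$ and $v_L(y)\geq c-1/L$. By \eqref{eq:L}, such points have total volume at most $2r^{m+2}$. For small $r$ this contradicts (A). So $v_L\leq c$ on $E_r$. Since $kh=-k^2$, we obtain there
\begin{align*}
\scal_g+2\dv Z_r-|Z_r|^2&=S(g,t)-2X_L(k)-2k(v_L+h)-k^2|X_L|^2\\
&\geq\sigma+k^2-2|dk|-2ck,
\end{align*}
which is positive by \eqref{eq:k}.
\end{proof}

\subsection{Shrinking the bubble}

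Moving $\Sigma$ inward by $r$ increases its mean curvature by about $r|\II|^2$. This is of no use at a zero of $\II$ close to the singular set, where we do not control $X_L$ either. We therefore spread the gain by an auxiliary function.

Let $\Sigma_r\subseteq\Sigma$ be a domain containing all points of $\partial E$ at distance at least $r^2$ from the singular set. Let $w=w_r$ solve
\begin{equation}\label{eq:w}
w-r^2\Delta_\Sigma w=\frac{r^2|\II|^2}{1+r^2|\II|^2}\ \text{ on }\Sigma_r,\qquad w=0\ \text{ on }\partial\Sigma_r .
\end{equation}
Then $0\leq w\leq1$. Extend $w$ by zero to a continuous function on $\partial E$. Put $\vartheta=r^{2/3}$ and
\[
C_r=\bigl\{x\in\overline E: d(x,y)\geq r(1+\vartheta w(y))\text{ for all }y\in\partial E\bigr\}.
\]
This is a compact set with $E_{2r}\subseteq C_r\subseteq E_r$.

\begin{lem}\label{lem:barrier}
For small $r$, the set $C_r$ has a $Z_r$-barrier at every boundary point.
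\end{lem}

\begin{proof}
Otherwise there are points $x_r\in\partial C_r$ without a barrier, for a sequence $r\to0$. Choose $y_r\in\partial E$ with $d(x_r,y_r)=r(1+\vartheta w(y_r))$. We pass to subsequences freely, and implied constants may depend on the sequence.

\emph{Blow-up.} Use the metric $r^{-2}g$ and normal coordinates centered at $y_r=0$. By (B), $E$ converges to a minimizer $E_\infty\subseteq\R^m$ with $0\in\partial E_\infty$. The points $x_r$ converge to a unit vector $x_\infty$, and the open unit ball about $x_\infty$ lies in $E_\infty$. By (C), the origin is a regular point. By (B), Lemma~\ref{lem:bubble} and elliptic regularity, the boundaries converge smoothly near the origin. In particular, their intersection with a fixed small ball lies in the interior of $\Sigma_r$. Equation \eqref{eq:w} now reads
\begin{equation}\label{eq:wscaled}
w-\Delta_\Sigma w=\frac{|\II|^2}{1+|\II|^2}.
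\end{equation}
By the Schauder estimates, $w$ converges smoothly near $0$ to a solution $w_\infty\geq0$ of the same equation on $\partial E_\infty$.

\emph{A candidate barrier.} In what follows, $\nu$, $\II$, $w$ and the derivatives of $w$ are evaluated at $y_r$ unless an argument is given. Put $n=-x_r/|x_r|$. The function $d(x_r,\cdot)-\vartheta w$ on $\partial E$ is minimal at $y_r$, so the part of $n$ tangent to $\Sigma$ is $n^\top=\vartheta\nabla w$. Both $n$ and $\nu$ tend to $-x_\infty$. Hence $n=\nu+O(\vartheta)$ and $\langle n,\nu\rangle=1+O(\vartheta^2)$.

Fix $\lambda>0$ with $\lambda(1+|\II|)\leq1$ along the sequence. For small $\zeta\in\R^m$ put $\xi=(1+\lambda\II)\zeta^\top\in T_0\Sigma$. Let
\[
\Pi(\zeta)=\xi-\tfrac12\II(\xi,\xi)\nu+O(|\xi|^3)
\]
be the point of $\Sigma$ above $\xi$, and define
\[
\phi(x_r+\zeta)=1+\vartheta w(\Pi(\zeta))-d\bigl(x_r+\zeta,\Pi(\zeta)\bigr).
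\]
Then $\phi\leq0$ on $C_r$, $\phi(x_r)=0$ and $\nabla\phi(x_r)=n$. On bounded sets, the rescaled metric is Euclidean up to $O(r^2)$ in $C^2$. The same holds for its distance function away from the diagonal. Taylor expansion therefore gives, at $x_r$ and for $|\zeta|=1$,
\[
\nabla^2\phi(\zeta,\zeta)=\langle n,\nu\rangle\II(\xi,\xi)+\vartheta\nabla^2w(\xi,\xi)-\frac{|\xi-\zeta|^2-\langle\xi-\zeta,n\rangle^2}{|x_r|}+O(r^2).
\]
This is $O(\vartheta^2)$ both for $\zeta=n$ and for $\zeta=\nu$. So the traces over $n^\perp$ and over $T_0\Sigma$ agree up to $O(\vartheta^2)$. For $\zeta\in T_0\Sigma$ we have $\xi-\zeta=\lambda\II\zeta$. Since $|x_r|\geq1$, it follows that
\begin{align*}
\tr_{n^\perp}\nabla^2\phi
&\geq\tr\II+2\lambda|\II|^2-\lambda^2(|\II|^3+|\II|^2)+\vartheta\Delta_\Sigma w-O(\vartheta|\II|+\vartheta^2)\\
&\geq\tr\II+(\lambda-\vartheta)|\II|^2+\vartheta w-O(\vartheta|\II|+\vartheta^2)\\
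&\geq\tr\II+\vartheta w-O(\vartheta^2).
\end{align*}
The second line uses \eqref{eq:wscaled}, and the third uses Young's inequality.

Now return to the metric $g$, which divides mean curvatures by $r$. Let $H_r$ be the mean curvature of $\{\phi\leq0\}$ at $x_r$, and continue to write $n$ for its unit normal. By Lemma~\ref{lem:bubble} and $h\geq-k$,
\begin{equation}\label{eq:final}
H_r-\langle Z_r,n\rangle\geq c-k(x_r)\bigl(1-\langle X_L(x_r),n\rangle\bigr)+r^{-1/3}w(y_r)-o(1).
\end{equation}
We show that the right side is eventually positive. Then $\phi$ is a barrier at $x_r$, which is the desired contradiction.

\emph{Case $w_\infty(0)>0$.} The right side of \eqref{eq:final} tends to infinity, because $|X_L|\leq1$.

\emph{Case $w_\infty(0)=0$.} The strong maximum principle for \eqref{eq:wscaled} shows that $w_\infty$ vanishes near $0$. Hence so does the second fundamental form of $\partial E_\infty$. The regular part is analytic and connected, so $E_\infty$ is a half-space with outer normal $-x_\infty$.

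Blow up the epigraphs $\mathcal E_{x_r}$ by the same factors. They subconverge to a minimizer $\mathcal E_\infty\subseteq\R^{m+1}$ with $(x_\infty,0)$ on its boundary. Lemma~\ref{lem:drift} gives $v_L(x_r)\leq c$. So, before rescaling, every $(y,z)\in\mathcal E_{x_r}$ with $z\leq1$ has $v_L(y)\leq c+1/L$. By \eqref{eq:L}, this implies $\mathcal E_\infty\subseteq E_\infty\times\R$. By (C), $\mathcal E_\infty$ is a half-space with outer normal $(-x_\infty,0)$. The normals converge by (B), so $\langle X_L(x_r),n\rangle\to1$. The right side of \eqref{eq:final} is thus at least $c-o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:doubling}]
Fix $r$ so small that Lemmas~\ref{lem:drift} and \ref{lem:barrier} apply and $A\subseteq\operatorname{int}C_r$. Lemma~\ref{lem:smoothing} gives a domain $\Omega\subseteq C_r\subseteq U$ which contains $A$ in its interior and satisfies \eqref{eq:goal} with $Z=Z_r$. Put $c_m=4(m-1)/(m-2)>4$. For $f\not\equiv0$, the divergence theorem for the unweighted measure gives
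\begin{multline*}
\int_\Omega\bigl(c_m|df|^2+\scal_gf^2\bigr)+2\int_{\partial\Omega}\langle Z,\nu\rangle f^2\\
\geq\int_\Omega|2\nabla f+fZ|^2+\bigl(\scal_g+2\dv Z-|Z|^2\bigr)f^2>0 .
\end{multline*}
On each component of $\Omega$, let $f>0$ be the first eigenfunction of this quadratic form. Then $-c_m\Delta f+\scal_gf>0$, and $c_m\nu(f)+2\langle Z,\nu\rangle f=0$ on the boundary. So $f^{4/(m-2)}g$ has psc. Its mean curvature is a positive multiple of
\[
Hf+\tfrac12c_m\nu(f)=(H-\langle Z,\nu\rangle)f>0 .
\]
The double of a psc manifold with strictly mean convex boundary admits psc by \cite[Theorem 5.7]{GL80a}.
\end{proof}

\section{Fiber bundles and low codimension}\label{sec:bundles}

\subsection{From wide bands to products with a torus}

We use the following consequence of the surgery theorem of Gromov--Lawson \cite{GL80b} and Schoen--Yau \cite{SY79}; see \cite{EF21} for this formulation. Let $\xi$ be a stable vector bundle over a space $Y$. A \emph{$\xi$-manifold} is a manifold with a map to $Y$ and a stable isomorphism of its tangent bundle with the pullback of $\xi$.

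\begin{thm}[Bordism theorem]\label{thm:bordism}
Let $W_0$ and $W_1$ be bordant closed $\xi$-manifolds of dimension at least five. If $W_0$ admits psc and $W_1\to Y$ is $2$-connected, then $W_1$ admits psc.
\end{thm}

\begin{prop}\label{prop:band}
Let $Y$ be a manifold of dimension $m\geq5$. Let $N\subseteq Y$ be a closed submanifold of codimension $q\geq1$ with framed normal bundle, such that $N\hookrightarrow Y$ is $2$-connected. Let $O\subseteq Y$ be open, equipped with $g$ and $t$ such that $S(g,t)\geq\sigma>0$. Suppose that $f\colon O\to T^{q-1}\times\R$ is a smooth map with the following properties.
\begin{enumerate}
\item[(i)] The set $A=f^{-1}(T^{q-1}\times\{0\})$ has a relatively compact $\ell$-neighborhood in $O$, for some $\ell>\pi/\sqrt\sigma$.
\item[(ii)] Some point of $T^{q-1}\times\{0\}$ is a regular value whose preimage is framed bordant to $N$ in $Y$.
\end{enumerate}
Then $N\times T^q$ admits psc.
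\end{prop}

\begin{proof}
Let $\mathcal B_*(-)$ be the homology theory given by bordism of $TY$-manifolds. The classes with a psc representative form a subgroup $\mathcal B^+_m(T^q)$ of $\mathcal B_m(T^q)$. It is preserved by all self-maps of $T^q$.

Theorem~\ref{thm:doubling} gives a domain $\Omega\subseteq O$ around $A$ whose double $W$ admits psc. As the boundary of $\Omega\times[0,1]$, it is a $TY$-manifold. Write $f=(f_1,f_2)$, and choose $\delta>0$ with $|f_2|>\delta$ on $\partial\Omega$. We map $W$ to $T^{q-1}$ by using $f_1$ on both copies of $\Omega$. We map it to the circle $\R/\{|x|\geq\delta\}$ by using $f_2$ on the first copy and the base point on the second. This defines $z\in\mathcal B_m^+(T^q)$. By (ii), a regular fiber of $W\to T^q$ represents $\pm[N]\in\mathcal B_{m-q}(\mathrm{pt})$.

Give each circle the framing that bounds a disk. By the suspension isomorphism, there is a unique expansion
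\[
z=\sum_{I\subseteq\{1,\dots,q\}}z_I\times[T^I],\qquad z_I\in\mathcal B_{m-|I|}(\mathrm{pt}),
\]
over the coordinate subtori. A generic point of $T^q$ misses the proper subtori, so the top coefficient is $\pm[N]$. Let $p_i\colon T^q\to T^q$ send the $i$-th coordinate to the base point. Then $(p_i)_*$ kills the terms with $i\in I$ and fixes the others. Consequently
\[
\pm[N\times T^q]=\prod_{i=1}^q\bigl(1-(p_i)_*\bigr)z\in\mathcal B_m^+(T^q).
\]
The map $N\times T^q\to Y\times T^q$ is $2$-connected, so Theorem~\ref{thm:bordism} applies over $Y\times T^q$.
\end{proof}

\subsection{Aspherical bases}

We prove a more general form of Theorem~\ref{thm:main}. The use of a tube around a torus in $\R^q$ goes back to Gromov \cite{Gro18} and also occurs in \cite{OAI26a}.

\begin{thm}\label{thm:general}
Let $Y$ be a Riemannian manifold of dimension $m\geq5$ with uniformly positive scalar curvature. Let $\tilde B$ be the universal covering of a closed aspherical Riemannian manifold $B$ of dimension $q\geq1$, and let $\varphi\colon Y\to\tilde B$ be smooth, proper and Lipschitz. If $N=\varphi^{-1}(b)$ is a regular fiber and $N\hookrightarrow Y$ is $2$-connected, then $N\times T^q$ admits psc.
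\end{thm}

\begin{proof}
Let $\scal\geq2\sigma>0$ on $Y$, and fix $\ell>\pi/\sqrt\sigma$. Rescale $B$ so that its diameter is at most $1$ and $\varphi$ is $\frac12$-Lipschitz. Put $G=\pi_1(B)$ and $\mathcal N=G\cdot b$.

\emph{Choice of scales.} For $R\geq2$, a ball of radius $20R$ contains at most $e^{CR}$ points of $\mathcal N$, with $C$ independent of $R$. A greedy coloring thus partitions $\mathcal N$ into non-empty sets $\mathcal N_1,\dots,\mathcal N_K$, where $K\leq e^{CR}$ and distinct points of the same set are more than $20R$ apart. Fix $R$ so large that
\begin{equation}\label{eq:R}
C_m(1+\log K)R^{-2}\leq\sigma .
\end{equation}

Let $P$ be the simplicial complex whose simplices are the subsets of $\mathcal N$ of diameter at most $10R$. We give it the $\ell^1$-metric in barycentric coordinates. The group $G$ is torsion-free, so it acts freely and cocompactly on $P$. Since $\tilde B$ is contractible, there is a continuous equivariant map $\psi\colon P\to\tilde B$. By cocompactness, $\psi$ is uniformly continuous, and it maps each simplex to within a fixed distance $D$ of each of its vertices.

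Likewise, the two projections $\tilde B\times\tilde B\to\tilde B$ are equivariantly homotopic. By cocompactness there is $D'$ with the following property: any two maps to $\tilde B$ at distance at most $D+5R+1$ are joined by a homotopy whose tracks have diameter at most $D'$. Choose a domain $Y_0\subseteq Y$ whose interior contains the preimage under $\varphi$ of the closed $(D'+1)$-ball about $b$.

Finally, embed $T^{q-1}\times\R$ as an open subset $\mathcal T$ of the unit ball about $b$, with $b\in T^{q-1}\times\{0\}$. Choose $\delta\in(0,1)$ such that the closed $3\delta$-neighborhood of $T^{q-1}\times\{0\}$ lies in $\mathcal T$.

\emph{Deformation.} Choose smooth functions $F_i$ on $Y_0$ with $|dF_i|<1$ and
\[
|F_i-\dist(\varphi(\cdot),\mathcal N_i)|\leq1 .
\]
Extend them smoothly to the double of $Y_0$. Extend the metric as well, making it so large outside $Y_0$ that $|dF_i|\leq1$ everywhere. Apply Proposition~\ref{prop:short} with $t=0$ and a small $\varepsilon$ to be chosen below. By \eqref{eq:R}, we have $S(g',t')\geq\sigma$ on $Y_0$ for every choice of $\varepsilon$.

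Let $\chi\colon\R\to[0,1]$ be smooth and $1$-Lipschitz, equal to $1$ on $(-\infty,2R]$ and to $0$ on $[3R,\infty)$. For $a\in\mathcal N_i$ and $x\in Y_0$ set
\[
\lambda_a(x)=\begin{cases}\chi(F'_i(x))&\text{if }d(\varphi(x),a)<10R,\\0&\text{otherwise.}\end{cases}
\]
If $\lambda_a(x)\neq0$, then $\varphi(x)$ lies within $4R+1\leq5R$ of a point of $\mathcal N_i$. By the separation of $\mathcal N_i$, that point is $a$. So $\lambda_a$ is smooth, and at most $K$ of these functions are non-zero at any point. At least one of them equals $1$, because $\varphi(x)$ is within distance $1$ of $\mathcal N$ and $R+2\leq2R$. Dividing by their sum gives a map $\lambda\colon Y_0\to P$ which expands $g'$-lengths by a factor of at most $2K\varepsilon$.

Now choose $\varepsilon$ so small that $\psi\circ\lambda$ takes every path of $g'$-length at most $\ell$ to a set of diameter less than $\delta$. Let $f\colon Y_0\to\tilde B$ be smooth and $\delta$-close to $\psi\circ\lambda$, with $b$ as a regular value.

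\emph{The band.} We have $d(f,\varphi)\leq D+5R+1$. Hence $f$ and $\varphi$ are joined by a homotopy under which $\partial Y_0$ never meets the unit ball about $b$. It follows that $O=f^{-1}(\mathcal T)$ lies in the interior of $Y_0$, and that $f^{-1}(b)$ is framed bordant to $N$. Moreover, $f$ maps the $\ell$-neighborhood of $f^{-1}(T^{q-1}\times\{0\})$ in $(O,g')$ into the $3\delta$-neighborhood of $T^{q-1}\times\{0\}$. So this $\ell$-neighborhood is relatively compact in $O$, and Proposition~\ref{prop:band} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $Y\to\tilde B$ be the pullback of the bundle, with the metric lifted from $M$. The projection is proper and Lipschitz. The inclusion of a fiber is a homotopy equivalence, since $\tilde B$ is contractible. Apply Theorem~\ref{thm:general}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:index}]
After multiplying the total space and the base by a torus, we may assume $m\geq5$. The K-theory of $\Cs_\epsilon(\Lambda\times\Z)$ splits into that of $\Cs_\epsilon\Lambda$ and a shifted copy. The Rosenberg index of $N\times S^1$ has $\pm\alpha^\Lambda(N)$ as its component in the shifted copy. By induction, $N\times T^q$ has non-zero Rosenberg index and thus no psc metric. Now use Theorem~\ref{thm:main}.
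\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:eleven}]
We remove the circles from $N\times T^q$ one at a time, by the usual argument. Let $N'$ be closed, connected and oriented, with $5\leq\dim N'\leq10$, and let $N'\times S^1$ have psc. After a small perturbation of the metric, the homology class of $N'$ has a smooth area-minimizing representative \cite{Sma93,CMS23,CMSW25}. This hypersurface admits psc \cite{SY79}. Replace its multiple components by parallel copies. Since $S^1$ is a $K(\Z,1)$, the result is framed bordant to $N'$ in $N'\times S^1$. Project to $N'$ and apply Theorem~\ref{thm:bordism} with $\xi=TN'$.
\end{proof}

\subsection{Codimension one and two}

\begin{proof}[Proof of Theorem~\ref{thm:lowcodim}]
As in \cite{HPS15,Zei17}, let $Y\to M$ be the covering with fundamental group $\Lambda$. It is complete with uniformly positive scalar curvature, and $N$ lifts to a $2$-connected embedding $N\hookrightarrow Y$.

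If $q=1$, every loop in $Y$ can be homotoped into $N$ and then pushed off it. So $N$ separates $Y$. Apply Theorem~\ref{thm:general} with $B=S^1$ to a smoothing of the signed distance from $N$.

Let $q=2$. The Thom class of $N$ restricts to the Euler class on $N$, which is zero. Since $H^2(Y;\Z)\to H^2(N;\Z)$ is injective, the Thom class vanishes in $H^2(Y;\Z)$. It is therefore the coboundary of a class represented by a smooth map $\theta\colon Y\setminus N\to S^1$ of degree one on the meridian. After a homotopy, $\theta$ is the angular coordinate near $N$ for some framing of the normal bundle. Let $\rho$ be a proper Lipschitz function which is smooth and positive off $N$ and equals $\dist(\cdot,N)$ near $N$. Then $\rho\theta\colon Y\to\R^2$ is smooth and proper, with regular fiber $N$ over $0$. All its regular fibers are thus framed bordant to $N$. Choose a regular value of large modulus $\rho_0$. Proposition~\ref{prop:band} applies to $O=Y\setminus N$, $t=0$ and $f=(\theta,\rho-\rho_0)$.
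\end{proof}

\subsection{The index of the total space}

We finish with the complement announced in the introduction. It is an application of the partial assembly map of Chabert and Echterhoff \cite{CE01}, and we claim no novelty for the method. Its hypothesis holds for groups that embed coarsely into Hilbert space \cite{STU02}, and in particular for groups of finite asymptotic dimension.

\begin{prop}\label{prop:BC}
Let $M$ be spin and let $N\hookrightarrow M\twoheadrightarrow B$ be a fiber bundle with $B$ aspherical. Suppose that the Baum--Connes assembly map of $G=\pi_1(B)$ is injective for all separable coefficient algebras. Then $\alpha^\Lambda(N)\neq0\in\mathrm K_{m-q}(\Cs_\epsilon\Lambda)$ implies $\alpha^\Gamma(M)\neq0\in\mathrm K_m(\Cs_\epsilon\Gamma)$.
\end{prop}

\begin{proof}
Let $\Gamma$ act on $G=\Gamma/\Lambda$ from the left, and put $\mathcal D=C_0(G)\rtimes_\epsilon\Gamma$. Right translation makes $\mathcal D$ a $G$-algebra. Let $p_x\in\mathcal D$ be the indicator function of $x\in G$. The stabilizer of $1\in G$ is $\Lambda$ in $\Gamma$, and it is a copy of $\Gamma$ in $\Gamma\times G$. So there are full corners
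\[
p_1\mathcal Dp_1=\Cs_\epsilon\Lambda,\qquad p_1(\mathcal D\rtimes_\epsilon G)p_1=\Cs_\epsilon\Gamma .
\]
The modules $p_x\mathcal D$ form a flat $G$-equivariant bundle over $Y=\Gamma\backslash(\tilde M\times G)=\Lambda\backslash\tilde M$. Twist the Dirac operator of $Y$ with this bundle and push forward to $\tilde B$. This gives a class $z\in\mathrm{KK}^G_m(C_0(\tilde B),\mathcal D)$.

Assembly takes $z$ to the index of the Dirac operator of $M$ twisted with $\tilde M\times_\Gamma p_1(\mathcal D\rtimes_\epsilon G)$. Under the second Morita equivalence, this index is $\alpha^\Gamma(M)$. On the other hand, forget the $G$-action and restrict $z$ to an open ball in $\tilde B$. Over this ball $Y$ is a product, and the first Morita equivalence turns the twisting bundle into the Mishchenko bundle of $N$. The restriction is therefore the $q$-fold suspension of $\alpha^\Lambda(N)$, so $z\neq0$. Now $\tilde B$ is a cocompact model for $\underline{\mathrm E}G$, and the reduced assembly map factors through the maximal one. The hypothesis thus gives $\alpha^\Gamma(M)\neq0$ for both completions.
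\end{proof}

\end{document}
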